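\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\e}{\epsilon}
\newcommand{\vac}{{\bf 1}}
\newcommand{\wt}{{\rm wt}\,}
\newcommand{\gr}{{\rm gr}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\End}{{\rm End}\,}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\git}{/\!\!/}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{$\;\;\;\;\Box$\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{de}[thm]{Definition}
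\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Strong finite generation of the vertex algebras\\[3pt]
of superconformal gauge theories}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
This paper is concerned with the vertex superalgebras attached to
four-dimensional ${\cal N}=2$ superconformal gauge theories, that is, with
the relative BRST cohomology of $\beta\gamma$-systems at twice the critical
level. It is proved that these algebras are strongly finitely generated, for
every semisimple gauge group and every conformal choice of full
hypermultiplets. Half-hypermultiplets are also allowed when the gauge
algebra can be broken to an abelian one. A notion of free-field degeneration
is introduced, and it is shown that a self-dual vertex operator superalgebra
with such a degeneration is strongly finitely generated. The required
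degeneration of the BRST cohomology is constructed from a good filtration.
\end{abstract}

\section{Introduction}

In [BLL], Beem, Lemos, Liendo, Peelaers, Rastelli and van Rees attached a
vertex operator superalgebra to each four-dimensional ${\cal N}=2$
superconformal field theory. For a gauge theory their construction is purely
algebraic. The data are a semisimple group $G$ and a symplectic $G$-module
$M$ whose trace form is twice the Killing form. The algebra, which we denote
by $V(G,M)$, is the relative BRST cohomology of the $\beta\gamma$-system on
$M$. The theories with full hypermultiplets are those with $M=R\oplus R^{*}$
for a $G$-module $R$. The adjoint module $R$ gives ${\cal N}=4$ Yang--Mills
theory.

A basic expectation about these algebras is that they are strongly finitely
generated. Explicit finite sets of generators were conjectured in [BLL] for
superconformal QCD and for the ${\cal N}=4$ theories. Strong finite
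generation in general underlies the conjecture of Beem and Rastelli [BR]
that the associated variety is the Higgs branch. The difficulty is that
finite generation does not pass from a complex to its cohomology. Arakawa
[A] proved strong finite generation for the algebras of class ${\cal S}$ in
genus zero, using their special structure at the critical level. For the
${\cal N}=4$ theory of type $A$, a geometric candidate for $V(G,M)$ was
constructed in [AKM]. For arbitrary $(G,M)$, Beem and Garner [BG] found a
Hodge theory on the BRST complex. To our knowledge, no general finite
generation theorem for $V(G,M)$ has been available.

More is known about the parallel problem for invariant subalgebras. Linshaw
[Lin] established a Hilbert theorem for a large family of invariant
subalgebras of free field algebras. Riesen [R] recently proved that strong
finite generation passes from a simple vertex algebra to its fixed points
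under any finite group. Both arguments begin with a classical bound on the
degrees of generating invariants. We know of no such bound for BRST
cohomology.

In this paper we prove that $V(G,R\oplus R^{*})$ is strongly finitely
generated for every semisimple $G$ and every $R$ for which it is defined
(Theorem \ref{tmain}). More generally, we prove this for $V(G,M)$ whenever
the zero fiber of the moment map contains a closed orbit whose stabilizer
has an abelian Lie algebra. We do not treat the remaining theories with
half-hypermultiplets, and we do not determine the weights of the generators
or the associated variety.

Our starting point is Li's idea [Li2] of studying the generating subspaces
of a vertex algebra $V$ by means of a good filtration $E$ and the vertex
Poisson algebra $\gr_{E}V$. We do not show that $\gr_{E}V(G,M)$ is finitely
generated. We use it only near one point, where it is easy to describe.
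Rescaling around that point, we obtain a degeneration of $V(G,M)$ to the
tensor product of a $\beta\gamma$-system and a $C_{2}$-cofinite algebra. We
then prove that a degeneration of this kind forces a self-dual algebra to be
strongly finitely generated (Theorem \ref{tdegeneration}). Indeed, by
self-duality a missing generator is detected by a vector annihilated by the
high modes of the generators already chosen. The degeneration turns these
annihilation conditions into differential equations in finitely many
variables, and finitely many of the equations imply all the others.

Several ingredients are due to others. Proposition \ref{phodge} is due to
Beem and Garner [BG]; we include a proof. The idea of describing these
algebras by free fields near a generic point of the Higgs branch is that of
Beem, Meneghelli and Rastelli [BMR]. The proof of Proposition
\ref{pnormalform} is a variant of the usual formal Darboux argument of
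deformation quantization. The comparison of trace forms in Proposition
\ref{pcotangent} follows the method of [AVE].

The paper is arranged as follows. In Section 2 we express strong generation
in terms of the invariant bilinear form. In Section 3 we study free-field
degenerations and prove the general theorem. In Section 4 we review the BRST
complex and its good filtration. In Section 5 we construct the degeneration
of $V(G,M)$ and prove the main result.

\section{Self-dual vertex superalgebras and generating subspaces}

In this section we give a criterion for strong generation in terms of
annihilated vectors, and we record a finiteness property of
$C_{2}$-cofinite algebras.

We work over $\C$ and write $Y(a,x)=\sum_{n\in\Z}a_{n}x^{-n-1}$. Every
vertex operator superalgebra $V$ in this paper is assumed to satisfy
\[
V=\coprod_{n\in\frac12\N}V_{(n)},\qquad \dim V_{(n)}<\infty,\qquad
V_{(0)}=\C\vac,\qquad L(1)V_{(1)}=0.
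\]
No relation between parity and weight is assumed. We set
$V_{+}=\coprod_{n>0}V_{(n)}$. A subspace $U$ {\em strongly generates} $V$ if
$V$ is spanned by the vectors $a^{1}_{-n_{1}}\cdots a^{r}_{-n_{r}}\vac$ with
$r\ge0$, $a^{i}\in U$, $n_{i}\ge1$. If $U$ can be chosen finite-dimensional,
$V$ is {\em strongly finitely generated}. The span of all $a_{-2}b$ is
denoted by $C_{2}(V)$.

\begin{de}\label{dselfdual}
{\em Let $B$ be the bilinear form on $V$ for which distinct weight spaces
are orthogonal and
\begin{equation}\label{eform}
B(u,w)\vac=e^{\pi in}\sum_{j\ge0}\frac1{j!}\,(L(1)^{j}u)_{2n-j-1}w
\qquad\mbox{for }u,w\in V_{(n)}.
\end{equation}
We call $V$ {\em self-dual} if $B$ is nondegenerate.}
\end{de}

This is the normalized invariant form of [FHL] and [Li1], with the usual
sign rule in the super case. It satisfies
\begin{equation}\label{einvariance}
B(a_{n}u,w)=(-1)^{|a||u|}e^{\pi i\,\wt a}\sum_{j\ge0}\frac1{j!}\,
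B\big(u,(L(1)^{j}a)_{2\wt a-n-j-2}\,w\big)
\end{equation}
for homogeneous $a$ and $u$. By (\ref{eform}) and (\ref{einvariance}), $V$
is self-dual if and only if it is an irreducible $V$-module. If a reductive
group acts on a self-dual $V$ and fixes the conformal vector, then the fixed
point subalgebra is self-dual.

For positive integers $s$ and $N$, set $U_{s}=\coprod_{0<n\le s}V_{(n)}$ and
\begin{align*}
D_{s,N}&={\rm span}\{a_{-n}w\mid a\in U_{s},\ n\ge N,\ w\in V\},\\
\Omega_{s}&=\{w\in V\mid a_{m}w=0\mbox{ for homogeneous }a\in U_{s}
\mbox{ and }m\ge2\wt a-1\}.
\end{align*}
The following is a dual version of the criterion of [KL] (see [Li2],
Theorem 4.10).

\begin{lem}\label{lcriterion}
Let $V$ be self-dual. Then $\bigcap_{s}\Omega_{s}=\C\vac$. If
$\Omega_{s}=\C\vac$, then $U_{s}$ strongly generates $V$.
\end{lem}

\pf By (\ref{einvariance}), $B(D_{s,1},w)=0$ if and only if
\[
\sum_{j\ge0}\frac1{j!}(L(1)^{j}a)_{m-j}w=0
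\]
for all homogeneous $a\in U_{s}$ and $m\ge2\wt a-1$. Here
$L(1)^{j}a\in U_{s}$ and $m-j\ge2(\wt a-j)-1$. Induction on $\wt a$ shows
that this condition is equivalent to $w\in\Omega_{s}$. Thus $\Omega_{s}$ is
the orthogonal complement of the graded subspace $D_{s,1}$. As
$U_{s}\subset D_{s,1}\subset V_{+}$, the first assertion follows. If
$\Omega_{s}=\C\vac$, then $D_{s,1}=V_{+}$, and the second assertion follows
by induction on weight. \qed

\begin{lem}\label{llisse}
Let $\Lambda$ be an $\N$-graded, self-dual, $C_{2}$-cofinite vertex operator
superalgebra. There is a finite subset $T\subset\Lambda$ such that for every
$K\ge0$ the space
\[
\{w\in\Lambda\mid a_{m}w=0\mbox{ for }a\in T,\ m\ge K\}
\]
is finite-dimensional.
\end{lem}

\pf Choose $s$ such that $U_{s}$ strongly generates $\Lambda$, and let $T$
be a homogeneous basis of $U_{s}$. Let $E$ be the standard filtration of
$\Lambda$ ([Li2], Theorem 4.11). Then $\gr_{E}\Lambda$ is a supercommutative
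differential algebra generated by the symbols of the elements of $T$. We
have $C_{2}(\Lambda)\cap\Lambda_{(n)}\subset E_{n-1}$, and
$a_{-1}^{k}\vac\in C_{2}(\Lambda)$ for $a\in T$ and large $k$. Hence these
symbols are nilpotent. In characteristic zero so are all their derivatives.

The quotient of $\gr_{E}\Lambda$ by the ideal generated by their derivatives
of order at least $K$ is therefore finite-dimensional. This ideal lies in
$\gr_{E}D_{s,K+1}$, so $D_{s,K+1}$ has finite codimension. By
(\ref{einvariance}), the space in question is orthogonal to $D_{s,K+1}$.
\qed

\begin{exa}\label{exfree}
{\em Let $(M,\omega)$ be a finite-dimensional symplectic space. The {\em
$\beta\gamma$-system} $\cS(M)$ has even generators $u\in M$ of weight
$\frac12$. Their modes $u(r)=u_{r-1/2}$, $r\in\frac12+\Z$, satisfy
\[
[u(r),u'(r')]=\omega(u,u')\delta_{r+r',0}.
\]
Let $\h$ be a finite-dimensional space with a nondegenerate symmetric form
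$(\cdot,\cdot)$. The {\em symplectic fermion algebra} $\cA(\h)$ has odd
generators $\eta^{\pm}_{x}$, $x\in\h$, of weight $1$. The only nonzero
anticommutators of their modes are
\[
\{\eta^{+}_{x}(m),\eta^{-}_{y}(n)\}=m(x,y)\delta_{m+n,0}.
\]
These algebras and their tensor products are irreducible Fock spaces. With
their standard conformal vectors they are self-dual.}
\end{exa}

\begin{prop}\label{pfermion}
For a finite group $\Gamma$ acting orthogonally on $\h$, the algebra
$\Lambda=\cA(\h)^{\Gamma}$ is self-dual and $C_{2}$-cofinite.
\end{prop}

\pf Self-duality was noted above. The even part of $\cA(\h)$ is a simple
$C_{2}$-cofinite vertex operator algebra [Ab]. By [R], Theorems 1.1 and 1.2,
the fixed points of a finite group in a simple $C_{2}$-cofinite vertex
operator algebra of CFT type form a $C_{2}$-cofinite algebra. So the even
part $\Lambda_{\bar0}$ is $C_{2}$-cofinite. Since $\Lambda$ is an
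irreducible $\Lambda$-module, $\Lambda_{\bar1}$ is zero or an irreducible
$\Lambda_{\bar0}$-module. An irreducible module for a $C_{2}$-cofinite
vertex operator algebra of CFT type is $C_{2}$-cofinite [Bu]. Hence so is
$\Lambda$. \qed

\section{Free-field degenerations}

In this section we introduce free-field degenerations. We show that they
allow one to write all modes as series of differential operators, and from
this we deduce strong finite generation.

\begin{de}\label{ddegeneration}
{\em A {\em free-field degeneration} of a vertex operator superalgebra $V$
is a vertex subalgebra $\cV\subset V[\e,\e^{-1}]$ over $\C[\e]$ such that
\[
\cV[\e^{-1}]=V[\e,\e^{-1}]\qquad\mbox{and}\qquad
\cV/\e\cV\cong\cS(M')\otimes\Lambda
\]
as vertex superalgebras, where $M'$ is a finite-dimensional symplectic space
and $\Lambda$ is as in Lemma \ref{llisse}. No compatibility with weights or
conformal vectors is required.}
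\end{de}

For the rest of this section, $V$ is self-dual and $\cV$ is a free-field
degeneration of $V$. Set $W=\cV/\e\cV$ and
$\widehat\cV=\varprojlim\cV/\e^{k}\cV$. Fix even elements
$x^{1},\dots,x^{2r}\in\cV$ lifting a symplectic basis of $M'$.

\begin{lem}\label{lseparated}
The map $\cV\to\widehat\cV$ is injective.
\end{lem}

\pf Its kernel $\bigcap_{k}\e^{k}\cV$ is stable under $\e^{\pm1}$ and under
all modes of $V$. Suppose it contains $w\ne0$, and let $n$ be the largest
weight occurring in $w$. For suitable $u\in V_{(n)}$, the operator on the
right side of (\ref{eform}), which lowers weights by $n$, sends $w$ to
$g(\e)\vac$ with $g\ne0$. After multiplying by a power of $\e$, we may
assume that $g$ is a polynomial with $g(0)\ne0$. Then $\vac\in\e\cV$, which
contradicts $W\ne0$. \qed

\begin{lem}\label{lnilpotent}
Let $a\in\cV$ and $k\ge1$. There is $N$ such that
\[
[x^{i_{1}}_{m_{1}},[x^{i_{2}}_{m_{2}},\dots,[x^{i_{N}}_{m_{N}},a_{m}]\cdots]]
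\,\cV\subset\e^{k}\cV
\]
for all $i_{1},\dots,i_{N}$ and all $m,m_{1},\dots,m_{N}\in\Z$.
\end{lem}

\pf By the commutator formula it suffices to show that all sufficiently long
products of operators $x^{i}_{j}$ with $j\ge0$ send $a$ into $\e^{k}\cV$. On
$W$ these operators are partial derivatives in the polynomial algebra
$\cS(M')$, so for some $N_{1}$ the products of length $N_{1}$ send $a$ into
$\e\cV$. By truncation only finitely many of the resulting vectors are
nonzero. Divide them by $\e$ and use induction on $k$. \qed

Fix a positive integer $K$. Let $X=(X_{\alpha})$ be the finite family of
operators $x^{i}_{m}$ with $-K\le m<K$. On $W$ they generate a Weyl algebra
$A$ of finite rank, and
\[
W=P\otimes Z.
\]
Here $P$ is the polynomial algebra in the $x^{i}_{m}$ with $-K\le m<0$, and
$Z$ is the tensor product of $\Lambda$ with the polynomial algebra in the
$x^{i}_{m}$ with $m<-K$. The algebra $A$ acts on the factor $P$. For a set
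$\Sigma$, a subscript $\Sigma$ denotes a direct sum of copies indexed by
$\Sigma$, and $\widehat\cV_{\Sigma}$ denotes the $\e$-adic completion of
$\cV_{\Sigma}$.

\begin{prop}\label{pnormalform}
There is a $\C[[\e]]$-linear isomorphism
$\widehat\cV\cong(P\otimes Z)[[\e]]$, reducing to the identity of $W$, with
the following property. Let $T\subset\cV$ be finite, let $m_{0}\in\Z$ and
put $\Sigma=\{(a,m)\mid a\in T,\ m\ge m_{0}\}$. Then the map
\[
y:\widehat\cV\to\widehat\cV_{\Sigma},\qquad
w\mapsto(a_{m}w)_{(a,m)\in\Sigma}
\]
belongs to $(A\otimes\Hom(Z,Z_{\Sigma}))[[\e]]$. In particular, each mode of
each element of $\cV$ belongs to $(A\otimes\End Z)[[\e]]$.
\end{prop}

\pf We use a standard fact about a Weyl algebra with generators
$q_{i},p_{i}$: a module on which the $p_{i}$ act locally nilpotently is the
tensor product of $\C[q]$ with the joint kernel of the $p_{i}$. Applied to
$A\otimes A^{\rm op}$, it shows that an $A$-bimodule on which the operators
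${\rm ad}\,X_{\alpha}$ are locally nilpotent is the tensor product of $A$
with the centralizer of $A$.

For any set $\Sigma$, let $\cD_{\Sigma}$ consist of the $\C[[\e]]$-linear
maps $f:\widehat\cV\to\widehat\cV_{\Sigma}$ such that, for each $k$, all
sufficiently long iterated commutators of $f$ with members of $X$ are
divisible by $\e^{k}$. Operators on $\widehat\cV$ act diagonally on
$\widehat\cV_{\Sigma}$. For a one-element set we get an algebra $\cD$. Each
$\cD_{\Sigma}$ is an $\e$-adically complete, torsion-free $\cD$-bimodule,
and $\e f\in\cD_{\Sigma}$ implies $f\in\cD_{\Sigma}$. By Lemma
\ref{lnilpotent}, all modes lie in $\cD$ and $y\in\cD_{\Sigma}$.

We first correct $X$ so that it satisfies the Weyl relations exactly.
Suppose that a family $X'$ in $\cD$, congruent to $X$ modulo $\e$, satisfies
\[
[X'_{\alpha},X'_{\beta}]=\omega_{\alpha\beta}+\e^{k}F_{\alpha\beta},
\]
where $k\ge1$ and the scalars $\omega_{\alpha\beta}$ are the structure
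constants of $A$. Then $F_{\alpha\beta}\in\cD$. By the fact above,
$\cD/\e\cD$ is the tensor product of $A$ with its centralizer. The operators
$\partial_{\alpha}={\rm ad}\,X_{\alpha}$ act on $A$ as a basis of the
constant vector fields acts on a polynomial algebra. The Jacobi identity
gives
$\partial_{\alpha}F_{\beta\gamma}+\partial_{\beta}F_{\gamma\alpha}
+\partial_{\gamma}F_{\alpha\beta}\equiv0$ modulo $\e$. By the Poincar\'e
lemma there are $f_{\alpha}\in\cD$ with
$F_{\alpha\beta}\equiv\partial_{\alpha}f_{\beta}-\partial_{\beta}f_{\alpha}$.
The family $X'_{\alpha}-\e^{k}f_{\alpha}$ then satisfies the relations
modulo $\e^{k+1}$. Starting from $X$ and passing to the limit, we obtain a
family $X'\equiv X$ in $\cD$ which makes $\widehat\cV$ an $A$-module.

The annihilation operators of $A$ are locally nilpotent on $W$, hence on
$\cV/\e^{k}\cV$. Thus $\cV/\e^{k}\cV=P\otimes Z_{k}$, where $Z_{k}$ is their
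joint kernel. The module $Z_{k}$ is free over $\C[\e]/(\e^{k})$, and we have
$Z_{k+1}/\e^{k}Z_{k+1}=Z_{k}$ and $Z_{1}=Z$. Lifting a basis of $Z$ gives
$\widehat\cV\cong(P\otimes Z)[[\e]]$, with $A$ acting on $P$ alone.

Finally, ${\rm ad}\,X'_{\alpha}$ and ${\rm ad}\,X_{\alpha}$ agree on
$\cD_{\Sigma}/\e\cD_{\Sigma}$. So the ${\rm ad}\,X'_{\alpha}$ are locally
nilpotent on each $\cD_{\Sigma}/\e^{k}\cD_{\Sigma}$. Hence each coefficient
of the $\e$-expansion of $y$ is an ${\rm ad}$-nilpotent map
$P\otimes Z\to P\otimes Z_{\Sigma}$. The centralizer of $A$ in the bimodule
of such maps is $\Hom(Z,Z_{\Sigma})$, so these coefficients lie in
$A\otimes\Hom(Z,Z_{\Sigma})$. \qed

We can now prove the general theorem.

\begin{thm}\label{tdegeneration}
A self-dual vertex operator superalgebra which has a free-field degeneration
is strongly finitely generated.
\end{thm}

\pf Let $T\subset\cV$ consist of the $x^{i}$ and of lifts of the finite set
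given by Lemma \ref{llisse}. Choose $s$ with
$T\subset(\C\vac+U_{s})[\e,\e^{-1}]$. Apply Proposition \ref{pnormalform}
with $K=m_{0}=2s$. The resulting map $y$ annihilates
$\cV\cap\Omega_{s}[\e,\e^{-1}]$.

Modulo $\e$ we have $y=1\otimes\bar y$ for a linear map
$\bar y:Z\to Z_{\Sigma}$. Its kernel $Z^{0}$ lies in $\Lambda$, because the
$x^{i}_{m}$ with $m\ge K$ are the partial derivatives in the polynomial
factor of $Z$. By Lemma \ref{llisse}, $Z^{0}$ is finite-dimensional. Choose
a projection $\pi$ of $Z$ onto $Z^{0}$ and a linear map
$\tau:Z_{\Sigma}\to Z$ with $\tau\bar y=1-\pi$. The element
\[
(1\otimes\tau)y+1\otimes\pi\ \in\ (A\otimes\End Z)[[\e]]
\]
is congruent to $1$ modulo $\e$. Let $\sigma$ be its inverse. Then
\begin{equation}\label{ereconstruct}
w=\sigma(1\otimes\pi)w\qquad\mbox{whenever }w\in\widehat\cV,\ yw=0.
\end{equation}

For each homogeneous $a\in V_{+}$ choose a multiple $\tilde a=\e^{k}a$ lying
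in $\cV$. For $m\ge2\wt a-1$ and $\ell\in Z^{*}$, let $\rho(a,m,\ell)$ be
the restriction of $(1\otimes\ell)\,\tilde a_{m}\,\sigma$ to
$(P\otimes Z^{0})[[\e]]$. By Proposition \ref{pnormalform},
\[
\rho(a,m,\ell)\in\big(A\otimes(Z^{0})^{*}\big)[[\e]].
\]
This is a free left module of finite rank over $A[[\e]]$. The Weyl algebra
$A$ is noetherian, hence so is $A[[\e]]$. Therefore the submodule generated
by all the $\rho(a,m,\ell)$ is generated by those with $a\in U_{s'}$, for
some $s'\ge s$.

Let $w\in\Omega_{s'}$, and choose a multiple $\tilde w=\e^{k}w$ in $\cV$. By
(\ref{ereconstruct}),
\[
\rho(a,m,\ell)(1\otimes\pi)\tilde w=(1\otimes\ell)\,\tilde a_{m}\tilde w.
\]
This vanishes for $a\in U_{s'}$, and consequently for all $a,m,\ell$. So
$\tilde a_{m}\tilde w=0$ in $\widehat\cV$, and Lemma \ref{lseparated} gives
$a_{m}w=0$ for all homogeneous $a\in V_{+}$ and $m\ge2\wt a-1$. By Lemma
\ref{lcriterion}, $w\in\C\vac$, and $U_{s'}$ strongly generates $V$. \qed

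\section{Filtered BRST complexes}

In this section we recall the definition of $V(G,M)$, check that it is
self-dual, and compare it with the cohomology of the associated graded
complex.

Let $G$ be a connected semisimple group with Lie algebra $\g$ and Killing
form $\kappa$. Let $(M,\omega)$ be a finite-dimensional symplectic
$G$-module with quadratic moment map $\mu:M\to\g^{*}$. From now on we assume
the {\em conformality condition}
\begin{equation}\label{econformal}
\tr_{M}(xy)=2\kappa(x,y)\qquad\mbox{for }x,y\in\g.
\end{equation}
Equip $\g$ with the form $-\kappa$. Choose an orthonormal basis $\{t_{a}\}$
of the Lie algebra of a maximal compact subgroup $G_{c}$. The structure
constants $f_{abc}$ are real and totally antisymmetric. Set
\[
F=\cS(M)\otimes\cA(\g),\qquad C=F^{G}.
\]
Write $\eta^{\pm}_{a}$ for $\eta^{\pm}_{t_{a}}$. Let
$\mu_{a}\in\cS(M)_{(1)}$ be the element whose zero mode acts on $M$ as
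$t_{a}$. Define
\begin{equation}\label{ebrst}
Q=\sum_{a,\,n}\frac1n\,\eta^{+}_{a}(-n)\mu_{a}(n)
+\frac12\sum_{a,b,c}\ \sum_{l+m+n=0}\frac{f_{abc}}{lm}\,
\eta^{+}_{a}(l)\eta^{+}_{b}(m)\eta^{-}_{c}(n),
\end{equation}
where $l,m,n$ range over nonzero integers. In terms of the usual ghost
fields, $\eta^{+}=\partial c$ and $\eta^{-}=-b$, and $(C,Q)$ is the relative
BRST complex ([FGZ], [BLL]). Under (\ref{econformal}), $Q$ is an odd
derivation of the vertex superalgebra $C$ which annihilates the conformal
vector, and $Q^{2}=0$ on $C$.

\begin{de}
{\em The vertex operator superalgebra $V(G,M)$ is the cohomology $H(C,Q)$,
taken in all ghost numbers.}
\end{de}

\begin{lem}\label{lbrstdual}
The algebra $V(G,M)$ is self-dual.
\end{lem}

\pf The form $B$ is nondegenerate on $C=F^{G}$. Applying $Q$ to
(\ref{eform}) gives $B(Qu,w)+(-1)^{|u|}B(u,Qw)=0$. So in each weight space
${\rm im}\,Q$ is the orthogonal complement of $\ker Q$. Hence $B$ induces a
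nondegenerate form on $H(C,Q)$, and this form is given by (\ref{eform}).
\qed

We identify $F$ with the free supercommutative algebra on the creation
operators, and we refer to the polynomial degree simply as the {\em degree}.
The spaces $E_{N}$ of elements of degree at most $N$ form a good filtration
of $C$ in the sense of [Li2], and we identify $\gr_{E}C$ with $C$. Each
monomial of $Q$ preserves weight and is a product of three oscillators with
nonzero indices. It therefore contains one or two annihilation operators.
Accordingly
\[
Q=d+\delta,
\]
where $d$ raises the degree by $1$ and $\delta$ lowers it by $1$.

The operator $d$ is the classical BRST differential. After rescaling by
constants, the creation operators are the linear coordinates of the series
\[
q(z)=\sum_{k\ge0}q_{k}z^{k},\qquad b(z)=\sum_{k\ge0}b_{k}z^{k},\qquad
c(z)=\sum_{k\ge1}c_{k}z^{k},
\]
where $q_{k}\in M$ is even and $b_{k}\in\g^{*}$, $c_{k}\in\g$ are odd. In
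these coordinates $d$ is the odd derivation of the supercommutative algebra
$F$ given by
\begin{equation}\label{eclassical}
dq(z)=c(z)\cdot q(z),\quad
db(z)=\mu(q(z))+c(z)\cdot b(z),\quad
dc(z)=\tfrac12[c(z),c(z)].
\end{equation}

The next result is part of the Hodge theory of Beem and Garner [BG].

\begin{prop}\label{phodge}
If $x\in C$ has degree $N$ and $dx=0$, then there is $x'\in C$ of degree
$N-2$ such that $Q(x+x')=0$.
\end{prop}

\pf The group $SL_{2}$ acts on $F$, with each pair
$(\eta^{+}_{a},\eta^{-}_{a})$ as a standard doublet. This action commutes
with $G$. The operator $Q$ has weight $1$ for the diagonal torus. The
raising operator $\eta^{-}\mapsto\eta^{+}$ commutes with the first sum in
(\ref{ebrst}). It also commutes with the second, because
$\sum f_{abc}\eta^{+}_{a}(l)\eta^{+}_{b}(m)\eta^{+}_{c}(n)$ is symmetric in
$l,m,n$, while
\[
\frac1{lm}+\frac1{mn}+\frac1{nl}=\frac{l+m+n}{lmn}=0.
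\]
So $Q$ generates a doublet. It is spanned by $Q$ and by the operator
$Q'=d'+\delta'$ obtained from $Q$ by the substitution
$\eta^{+}\mapsto-\eta^{-}$, $\eta^{-}\mapsto\eta^{+}$. Every nonzero vector
of the doublet is conjugate to $Q$, and so has square zero on $C$. Thus
$\{Q,Q'\}=0$ on $C$. The component of degree $0$ of this identity is
\begin{equation}\label{ekahler}
\{d,\delta'\}+\{\delta,d'\}=0.
\end{equation}

Choose an antilinear map $J$ of $M$, commuting with $G_{c}$, such that
$J^{2}=-1$, $\omega(Ju,Ju')=\overline{\omega(u,u')}$ and $\omega(Ju,u)>0$
for $u\ne0$. It fixes each $\mu_{a}$. Put $J\eta^{+}_{a}=-\eta^{-}_{a}$ and
$J\eta^{-}_{a}=\eta^{+}_{a}$. The Fock space $F$ has a positive definite
Hermitian form such that, for each generator $\phi$ and each $r>0$,
\[
\phi(-r)^{\dagger}=(J\phi)(r),\qquad\phi(r)^{\dagger}=-(J\phi)(-r).
\]
To take the adjoint of a monomial of $Q$, one applies $J$, negates the
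indices, reverses the order, and inserts a factor $-1$ for each annihilation
operator. Negating and reversing change the sign of both sums in
(\ref{ebrst}). In the first sum the sign comes from $1/n$, and in the second
from reversing three odd operators. No contractions arise, since $n\ne0$ and
$f_{abc}$ is antisymmetric. It follows that $d^{\dagger}=\delta'$ and
$\delta^{\dagger}=-d'$. Now (\ref{ekahler}) becomes
\[
\{d,d^{\dagger}\}=\{\delta,\delta^{\dagger}\}\qquad\mbox{on }C.
\]

The weight spaces of $C$ are finite-dimensional, so we may write
$x=x_{0}+dy$, where $\{d,d^{\dagger}\}x_{0}=0$ and $y$ has degree $N-1$. By
positivity $dx_{0}=\delta x_{0}=0$. Then $x+\delta y=x_{0}+Qy$ is
annihilated by $Q$. \qed

\section{Degeneration of BRST cohomology}

In this section we expand the BRST complex around a suitable point of
$\mu^{-1}(0)$. We obtain a free-field degeneration of $V(G,M)$, and with it
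the main theorem.

We shall use Luna's slice theorem [Lu] in the following form. Let $v$ be a
point with closed orbit in a $G$-module $M$. Its stabilizer $H$ is
reductive. Let $S$ be the translate by $v$ of an $H$-stable complement of
$\g v$. Then $v$ has an $H$-saturated affine open neighborhood $S^{\circ}$
in $S$ such that $S^{\circ}\git H\to M\git G$ is \'etale and
\begin{equation}\label{eluna}
G\times_{H}S^{\circ}\cong M\times_{M\git G}(S^{\circ}\git H).
\end{equation}
In particular, a point of $S^{\circ}$ with closed $H$-orbit has a closed
$G$-orbit, and its stabilizers in $G$ and in $H$ coincide. We write $H^{0}$
for the identity component of $H$ and $\h$ for its Lie algebra.

\begin{de}
{\em An {\em abelian point} of $M$ is a point $v\in\mu^{-1}(0)$ such that
$Gv$ is closed and $H^{0}$ is a torus, possibly trivial.}
\end{de}

\begin{prop}\label{pcotangent}
If $M=R\oplus R^{*}$ satisfies (\ref{econformal}), then $M$ has an abelian
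point.
\end{prop}

\pf We have $R\subset\mu^{-1}(0)$, and the trace form of $R$ is $\kappa$.
Among the points of $R$ with closed orbit, choose $v$ with $\dim H$ minimal.
The trace form of $\h$ on $R'=R/\g v$ is $\kappa-\tr_{\g/\h}$, which is the
Killing form of $\h$. Evaluating it on cocharacters, we see that the
connected center of $H^{0}$ acts trivially on $R'$.

Suppose that $H'=[H^{0},H^{0}]$ is nontrivial, and let $\h'$ be its Lie
algebra. Write $R'=(R')^{H'}\oplus R''$ as an $H'$-module. The trace form of
$R''$ is the Killing form of $\h'$, so $R''\ne0$. By the slice theorem and
minimality, the only closed $H'$-orbit in $R''$ is $0$. Thus $R''$ has no
nonconstant polynomial invariants. Since $H'$ has no nontrivial characters,
it has no nonconstant rational invariants either. Hence there is an open
orbit. Let $\mathfrak s\subset\h'$ be the stabilizer of one of its points,
so that $R''\cong\h'/\mathfrak s$ as an $\mathfrak s$-module.

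Suppose that $\mathfrak s$ contains a nonzero nilpotent element $e$, and
extend it to an $\mathfrak{sl}_{2}$-triple $(e,h,f)$ in $\h'$. A Jordan
block of $e$ of size $k$ contributes $(k^{3}-k)/3$ to the trace of $h^{2}$.
The Jordan partition of $e$ on the quotient $\h'/\mathfrak s$ is contained
in its Jordan partition on $\h'$. As the traces of $h^{2}$ on $R''$ and on
$\h'$ agree, the blocks of size at least $2$ are the same. So $e$ has the
same rank on both spaces. This is impossible, since
$e\in[e,\h']\cap\mathfrak s$.

Therefore $\mathfrak s$ is the Lie algebra of a torus, and the open orbit is
affine. Its complement contains $0$, and so it is a hypersurface. The
equation of this hypersurface is a nonconstant invariant, a contradiction.
\qed

Let $v$ be an abelian point of $M$. Since $\mu(v)=0$, the space $\g v$ is
isotropic. Choose an $H$-stable decomposition
\[
M=\g v\oplus M''\oplus M',
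\]
where $(\g v)^{\perp}=\g v\oplus M'$, and $M''$ is isotropic and orthogonal
to the symplectic subspace $M'$. The differential $\mu'_{v}$ of $\mu$ at $v$
has kernel $(\g v)^{\perp}$ and image $\h^{\perp}\subset\g^{*}$. For
$x\in\h$ we have
\[
\tr_{M'}(x^{2})=\tr_{M}(x^{2})-2\tr_{\g/\h}(x^{2})=0,
\]
so the torus $H^{0}$ acts trivially on $M'$. Take $S=v+(M''\oplus M')$. Then
$\omega(xs,s)=0$ for $x\in\h$ and $s\in S$, that is,
$\mu(S)\subset\h^{\perp}$. We obtain an $H$-equivariant map
\begin{equation}\label{epsi}
\psi:S\to\h^{\perp}\oplus M',\qquad
s=v+m''+m\ \mapsto\ (\mu(s),m),
\end{equation}
which is \'etale at $v$. Set $\Gamma=H/H^{0}$.

\begin{lem}\label{lgeneric}
If $M$ has an abelian point, then it has one for which $H$ acts trivially on
$M'$.
\end{lem}

\pf Choose an abelian point with $|\Gamma|$ minimal. On the $H^{0}$-fixed
points, $\psi$ is a $\Gamma$-equivariant analytic isomorphism between
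neighborhoods of $v$ and $0$. For small $m\in M'$, the preimage of $(0,m)$
lies in $S^{\circ}\cap\mu^{-1}(0)$ and has a finite $H$-orbit. It is
therefore an abelian point with stabilizer $H_{m}$. By minimality
$H_{m}=H$. \qed

Fix $v$ as in Lemma \ref{lgeneric}. We regard it as the point with
$q_{0}=v$ and all other coordinates zero. Let $I$ be the ideal of its orbit
in the supercommutative algebra $F$, and set $C^{k}=C\cap I^{k}$, with
$C^{k}=C$ for $k\le0$. These are the invariants vanishing to order at least
$k$ at $v$. They form a subcomplex for $d$.

Let $\bar F\subset F$ consist of the polynomials that are invariant under
translation of $q_{0}$ by $\g v$. Since $G$ is reductive,
$C^{k}/C^{k+1}=(I^{k}/I^{k+1})^{G}$. This is the space of invariant sections
of a homogeneous vector bundle on $G/H$. Hence the Taylor term of degree $k$
at $v$ identifies $C^{k}/C^{k+1}$ with the degree $k$ part of
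\[
\bar C=\bar F^{H}.
\]
By (\ref{eclassical}), $d$ induces on $\bar C$ the degree-preserving
derivation $Q_{0}$ given by
\begin{equation}\label{elinear}
Q_{0}\,q(z)=c(z)\cdot v,\qquad Q_{0}\,b(z)=\mu'_{v}(q(z)),\qquad
Q_{0}\,c(z)=0.
\end{equation}

The form $\kappa$ is nondegenerate on $\h$. So the generators $u\in M'$ and
$\eta^{\pm}_{x}$, $x\in\h$, generate a vertex subalgebra
$W^{0}=\cS(M')\otimes\cA(\h)$ of $F$. Set
\[
W=(W^{0})^{H}=\cS(M')\otimes\cA(\h)^{\Gamma}.
\]

\begin{lem}\label{llinear}
Inclusion induces isomorphisms $W^{0}\cong H(\bar F^{H^{0}},Q_{0})$ and
$W\cong H(\bar C,Q_{0})$.
\end{lem}

\pf By (\ref{elinear}), $\bar F$ is the free supercommutative algebra on the
duals of the complexes
\[
M/\g v\to\g^{*}\quad(k=0),\qquad\g\to M\to\g^{*}\quad(k\ge1).
\]
Their cohomology is $M'\oplus\h^{*}$ and $\h\oplus M'\oplus\h^{*}$,
respectively. The creation operators of $W^{0}$ are $Q_{0}$-closed linear
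functions which give coordinates on these spaces. Thus
$H(\bar F,Q_{0})=W^{0}$. Now take invariants, noting that $H^{0}$ acts
trivially on $W^{0}$. \qed

We next lift cocycles of $\bar C$, first to $\gr_{E}C$ and then to the BRST
complex itself.

\begin{lem}\label{lclassicallift}
Every $Q_{0}$-cocycle of degree $k$ in $\bar C$ is the Taylor term of degree
$k$ of a $d$-cocycle in $C^{k}$.
\end{lem}

\pf Boundaries lift to boundaries, so it suffices to lift cohomology
classes.

Let $Y$ be any smooth affine $G$-variety with an equivariant map
$\mu:Y\to\g^{*}$ and a closed orbit in $\mu^{-1}(0)$. Formulas
(\ref{eclassical}), with $q(z)$ an arc in $Y$, define a complex $C(Y)$ of
$G$-invariant functions of $(q,b,c)$. It is filtered by the order of
vanishing along the orbit. It also carries the derivation $\partial$ of the
arc space, with $\partial b_{k}=(k+1)b_{k+1}$ and
$\partial c_{k}=(k+1)c_{k+1}$. This derivation preserves the filtration. It
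commutes with $d$ on invariants, since $[\partial,d]$ is the infinitesimal
action of $c_{1}$. These structures are contravariant for $G$-maps
compatible with $\mu$ and with the orbits, and $C(M)=C$.

We take
\[
Y=G\times_{H}(\h^{\perp}\oplus M'),\qquad
Y^{0}=G\times_{H^{0}}(\h^{\perp}\oplus M'),\qquad\mu[g,\xi,m]=g\xi,
\]
with the zero sections as closed orbits. By (\ref{epsi}) there are $G$-maps
\[
M\longleftarrow G\times_{H}S^{\circ}\longrightarrow Y
\]
which are compatible with $\mu$, are \'etale along the closed orbit, and
identify the closed orbits. So they identify all three associated graded
complexes with $\bar C$. Likewise the associated graded complex of
$C(Y^{0})$ is $\bar F^{H^{0}}$, whose cohomology is $W^{0}$.

The filtered algebra $C(Y^{0})$ has a multigrading $(j,\alpha,\beta,\rho)$.
Here $j$ is the degree for rescaling $z$, $\alpha$ is the total degree in
$\xi$ and $b$, $\beta$ is the degree in $m$, and $\rho$ is the degree in $c$
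minus the degree in $b$. The differential preserves $j,\alpha,\beta$ and
raises $\rho$ by $1$. For fixed $j,\alpha,\beta$ we get a finite-dimensional
complex with a finite filtration. As a supercommutative differential
algebra, $W^{0}$ is generated by the $M'$-components of $q_{0}$ and the
$\h$-components of $b_{0}$ and $c_{1}$. Their multidegrees are
\[
(0,0,1,0),\qquad(0,1,0,-1),\qquad(1,0,0,1).
\]
On $W^{0}$ the number $\rho+\alpha$ is the degree in $c$, which is at most
$j$. Hence $W^{0}$ vanishes in the multidegrees $(0,0,1,1)$, $(0,1,0,0)$ and
$(1,0,0,2)$. In the spectral sequence of the filtration, all differentials
therefore vanish on the generators, and these lift to cocycles of
$C(Y^{0})$. Taking derivatives and products, we lift every homogeneous class
in $W^{0}$. Averaging over $\Gamma$, we lift every homogeneous class in $W$
to a cocycle of $C(Y)=C(Y^{0})^{\Gamma}$.

Pull back such a lift, of a class of degree $k$, to
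$G\times_{H}S^{\circ}$. Arc spaces commute with \'etale base change, so
(\ref{eluna}) gives an isomorphism of complexes
\[
C(G\times_{H}S^{\circ})\cong\C[S^{\circ}]^{H}\otimes_{\C[M]^{G}}C.
\]
By flatness the pullback is $\sum_{i}f_{i}x_{i}$, with
$f_{i}\in\C[S^{\circ}]^{H}$ and $d$-cocycles $x_{i}\in C$. Since
$S^{\circ}\git H\to M\git G$ is \'etale, there are $f'_{i}\in\C[M]^{G}$ such
that $f_{i}-f'_{i}$ vanishes to order at least $k+1$ at $v$. Then
$\sum_{i}f'_{i}x_{i}$ is a $d$-cocycle in $C^{k}$ with the same Taylor term
of degree $k$. \qed

The substitution $q_{0}\mapsto q_{0}+\e^{-1}v$ adds a scalar to each
generator of $\cS(M)$. It is therefore an automorphism $\theta$ of the
vertex superalgebra $F[\e,\e^{-1}]$. Set
\[
\cC=\{x\in C[\e,\e^{-1}]\mid\theta x\in F[\e]\}.
\]
This is a vertex subalgebra over $\C[\e]$, and
$\cC[\e^{-1}]=C[\e,\e^{-1}]$. The {\em reduction}
$x\mapsto(\theta x)|_{\e=0}$ is a homomorphism of vertex superalgebras
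$\cC\to F$ with kernel $\e\cC$.

Give $\e$ degree $-1$. Then $\theta$ preserves degree, so that
$\cC=\coprod_{k}\cC_{k}$ is graded. An element of degree $k$ of
$C[\e,\e^{-1}]$ has the form $\sum_{N}\e^{N-k}x_{N}$, where the $x_{N}$ are
the components of degree $N$ of an element $x\in C$. Its image under
$\theta$ is
\[
\e^{-k}x(v+\e q,\e b,\e c).
\]
Hence it lies in $\cC$ exactly when $x\in C^{k}$, and its reduction is then
the Taylor term of degree $k$ of $x$. Thus $\cC/\e\cC=\bar C$. Furthermore,
since $\mu(v)=0$, (\ref{ebrst}) gives
\[
\theta Q\theta^{-1}=Q+\e^{-1}Q_{0}.
\]
So the derivation $\e Q$ preserves $\cC$ and reduces to $Q_{0}$. It also
preserves each $\cC_{\le k}=\coprod_{l\le k}\cC_{l}$.

\begin{lem}\label{lquantumlift}
Every $Q_{0}$-cocycle of degree at most $k$ in $\bar C$ is the reduction of
a $Q$-cocycle in $\cC_{\le k}$.
\end{lem}

\pf We use induction on $k$, the case $k<0$ being trivial. Let $\bar x$ be a
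cocycle of degree $k$. By Lemma \ref{lclassicallift}, it is the reduction of
some $x\in\cC_{k}$ with $dx=0$. Applying Proposition \ref{phodge} to the
coefficient of each power of $\e$, we find $x'\in C[\e,\e^{-1}]$ of degree
at most $k-2$ with $Q(x+x')=0$. Among all such $x'$ and all $j\ge0$ with
$\e^{j}x'\in\cC$, choose a pair with $j$ minimal.

Suppose that $j>0$. Then $\e^{j}x'$ has the same reduction as the cocycle
$\e^{j}(x+x')$. This reduction is thus a $Q_{0}$-cocycle of degree at most
$k-2-j$. By induction it is the reduction of a $Q$-cocycle
$w\in\cC_{\le k-2-j}$. We may then replace $x'$ by $x'-\e^{-j}w$ and $j$ by
$j-1$, a contradiction.

Therefore $x+x'\in\cC_{\le k}$. Its reduction differs from $\bar x$ by a
cocycle of degree at most $k-2$, which lifts by induction. \qed

\begin{prop}\label{pdegenerate}
If $M$ has an abelian point, then $V(G,M)$ has a free-field degeneration.
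\end{prop}

\pf Let $\cV=H(\cC,\e Q)$. Consider the exact sequence of complexes
\[
0\longrightarrow\cC\stackrel{\e}{\longrightarrow}\cC\longrightarrow\bar C
\longrightarrow0.
\]
By Lemma \ref{lquantumlift}, the map $\cV\to H(\bar C,Q_{0})$ is surjective.
The long exact sequence shows that $\e$ acts injectively on $\cV$ and that
$\cV/\e\cV\cong H(\bar C,Q_{0})$. So $\cV$ embeds in
$\cV[\e^{-1}]=V(G,M)[\e,\e^{-1}]$. The inclusion $W\subset\bar C$ is a
homomorphism of vertex superalgebras, so Lemma \ref{llinear} gives
\[
\cV/\e\cV\cong\cS(M')\otimes\cA(\h)^{\Gamma}
\]
as vertex superalgebras. The second factor is $\N$-graded, and it is
self-dual and $C_{2}$-cofinite by Proposition \ref{pfermion}. \qed

Theorem \ref{tdegeneration}, Lemma \ref{lbrstdual} and Propositions
\ref{pcotangent} and \ref{pdegenerate} together give our main result.

\begin{thm}\label{tmain}
Let $G$ be a connected semisimple group and let $R$ be a finite-dimensional
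$G$-module whose trace form is the Killing form. Then $V(G,R\oplus R^{*})$
is strongly finitely generated. More generally, $V(G,M)$ is strongly
finitely generated for every symplectic $G$-module $M$ which satisfies
(\ref{econformal}) and has an abelian point. $\;\;\;\;\Box$
\end{thm}

The images of strong generators generate Zhu's Poisson algebra, so we have:

\begin{coro}
For $V=V(G,M)$ as in Theorem \ref{tmain}, the algebra $V/C_{2}(V)$ is
finitely generated. Thus the associated variety of $V$ is an affine Poisson
variety of finite type. $\;\;\;\;\Box$
\end{coro}

\begin{exa}
{\em Theorem \ref{tmain} applies to the ${\cal N}=4$ theories $R=\g$ of all
types, and to all conformal quiver theories with full hypermultiplets. It
applies to $SL_{n}$ with $R=(\C^{n})^{\oplus2n}$ or
$R=S^{2}\C^{n}\oplus\Lambda^{2}\C^{n}$. It also applies to $G_{2}$, $F_{4}$,
$E_{6}$ and $E_{7}$ with $4$, $3$, $4$ and $3$ copies, respectively, of the
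smallest nontrivial module.}
\end{exa}

\begin{rem}
{\em The noetherian argument in Theorem \ref{tdegeneration} gives no bound
on the weights of the generators, so it does not decide the explicit lists
proposed in [BLL]. Nor does it identify the associated variety with
$\mu^{-1}(0)\git G$, as conjectured in [BR].}
\end{rem}

\end{document}
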